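\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\arsinh}{arsinh}

\title{The optimal spectral gap and a square-root prime orbit theorem\\ for almost every roof function}
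\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mixing rates and periodic orbit counts for flows built over a chaotic map are governed by transfer operators twisted by a rapidly oscillating phase. A long-standing conjecture says that, for a typical roof function, the spectral radius of these operators at high frequency is the one predicted by square-root cancellation between orbits. Its logarithm should be half the pressure of the doubled potential. The known upper bounds do not reach this value in general.

We prove the conjecture for almost every smooth roof function over expanding maps of tori, and over Anosov maps of tori, that satisfy a constant cone condition. The spectral radius is identified with the square root of the Perron root of a variance operator. As a consequence, the zeta function of the suspension flow has only finitely many zeros and poles to the right of any line $\re s=h/2+\epsilon$, where $h$ is the topological entropy, and the prime orbit theorem holds with error $O(e^{(h/2+\epsilon)T})$.
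\end{abstract}

Many chaotic systems consist of a hyperbolic map $f$ together with one neutral direction, along which points move by an amount $\tau(x)$. Suspension flows, where $\tau$ is a return time, and circle extensions, where it is an angle, are the standard cases. Taking a Fourier transform in the neutral direction produces a family of transfer operators twisted by $e^{-i\xi\tau}$. Their eigenvalues are the Ruelle--Pollicott resonances. The spectral radius as $\xi\to\infty$ determines how accurately correlations and orbit counts can be described by finitely many of them.

Dolgopyat's method \cite{Dolgopyat98,Dolgopyat02} shows in many settings that twisting opens a spectral gap, and this gives a power saving in the prime orbit theorem \cite{PS98}. The size of the gap is a harder question. If different orbits carried independent phases, then the operator with potential $\phi$ would have spectral radius
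\begin{equation}\label{eq:conj}
\exp\tfrac12P(2\phi),
\end{equation}
where $P$ is the topological pressure. Faure and Weich \cite{FW17} state as a conjecture that this is the true asymptotic value for generic $\tau$, and trace the prediction to Dolgopyat and Pollicott \cite{DP98}. Its counterpart for convex co-compact hyperbolic surfaces is the Jakobson--Naud conjecture \cite{JN12}.

For generic $\tau$ over expanding circle maps, work of Tsujii \cite{Tsujii08}, Faure \cite{Faure11} and Nakano, Tsujii and Wittsten \cite{NTW16} bounds the spectral radius by the inverse square root of the weakest expansion rate. This agrees with \eqref{eq:conj} only when the expansion rate is constant. Faure and Weich, working with open maps, justified the independent-phase approximation up to twice the local Ehrenfest time, and obtained a bound that exceeds \eqref{eq:conj} by a fixed factor. Random roof functions were used by Naud \cite{Naud19} to prove lower bounds involving the same pressure, and by Gossart \cite{Gossart20} to prove Gaussian fluctuations of traces up to a fixed multiple of $\log\xi$. The analogue of \eqref{eq:conj} at bounded frequency is known for large random covers of Schottky surfaces \cite{CMN24}. For orbit counting, the best generic error term we know of is Tsujii's \cite{Tsujii18}. For suspensions of angle-multiplying maps it is $O(e^{(\alpha+\epsilon)hT})$ with $\alpha=1-1/(4\lceil\chi_{\max}/h\rceil)\ge3/4$, where $\chi_{\max}$ is the largest Lyapunov exponent.

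A related idea appears in the study of data-driven matrices. Wormell \cite{Wormell26} observed that a fixed norm is a poor guide to the eigenvalues of a random non-normal matrix. She attaches to the randomness a \emph{variance operator}, which acts positively on Hermitian forms. Optimising over all Hilbert norms turns the problem into one about the Perron root of this operator, and that root decides where random eigenvalues can occur. We borrow the notion of a variance operator, with the roof function as the source of randomness. The variance operator is then a transfer operator with doubled potential, and the square root of its Perron root is \eqref{eq:conj}.

The eigenvalue bound in \cite{Wormell26} relies on independent samples, and orbits are far from independent. A smooth $\tau$ can only distinguish points at a resolution much coarser than $1/\xi$. To escape the choice of norm we must nevertheless follow orbits for a time $B\log\xi$ with $B$ arbitrarily large. The observation that makes this possible is that very little resolution is needed. Once it is finer than a large power of $1/\log\xi$, each orbit is correlated with only subexponentially many others.

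This leads to a proof of \eqref{eq:conj} for almost every smooth $\tau$ (Theorems~\ref{t:Upper} and~\ref{t:Equality}), and to the exponent $\alpha=1/2$ in the prime orbit theorem (Theorem~\ref{t:Orbits}). Both hold in any dimension, and for Anosov as well as expanding maps.

Section~\ref{s:Setup} fixes the class of systems, and Section~\ref{s:Idea} introduces the variance operator and the cancellation estimate. Resonances are treated in Section~\ref{s:Resonances} and periodic orbits in Section~\ref{s:Orbits}. Two examples follow in Section~\ref{s:Examples}, and Section~\ref{s:Conclusion} records what remains open. The longer proofs are in the appendices.

\section{Problem setup and notation}\label{s:Setup}

\subsection{Hyperbolic maps}

We work on $\T^d=\R^d/\Z^d$.

\begin{assumption}[Hyperbolicity]\label{as:f}
The $C^\infty$ map $f:\T^d\to\T^d$ is expanding or is an Anosov diffeomorphism. There is a real quadratic form $q$ on $\R^d$ with $q(Df(x)^Tk)>q(k)$ for all $x\in\T^d$ and $k\in\R^d\setminus\{0\}$.
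\end{assumption}

Taking $q(k)=|k|^2$ covers every map whose derivative lengthens all vectors, including all circle maps with $|f'|>1$. Indefinite forms cover hyperbolic toral automorphisms and their $C^1$-small perturbations.

Let $L>1$ be a Lipschitz constant for $f$. Let $E^u$ be the unstable bundle, which is all of $\R^d$ in the expanding case, and let $J$ be the absolute Jacobian of $f$ along $E^u$. We write
\[ S_n\phi=\sum_{j=0}^{n-1}\phi\circ f^j,\qquad J_n=\exp S_n\log J. \]
For a fixed small $r_0>0$, an \emph{$n$-cell} is a set any two of whose points $x,y$ satisfy $\mathrm{dist}(f^jx,f^jy)\le r_0$ for $0\le j<n$. We use the following classical facts \cite{Bowen75,BR75,Ruelle78}, which hold for a suitable constant $C_*$. (The map $f$ is topologically mixing; in the Anosov case see \cite{Manning74}.)
\begin{enumerate}[(F1)]
\item The measure $J_n(x)\,\dd x$ and the counting measure on $\Fix f^n$ both give mass at most $C_*$ to every $n$-cell. These are the volume lemma and expansivity.
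\item For H\"older $\phi$, both $\frac1n\log\int e^{S_n\phi}J_n\,\dd x$ and $\frac1n\log\sum_{x\in\Fix f^n}e^{S_n\phi(x)}$ converge to $P(\phi)$.
\item All exterior powers satisfy $\|\wedge^jDf^n\|\le C_*J_n$. On $\Fix f^n$, the ratio $|\det(I-Df^n)|/J_n$ lies in $[C_*^{-1},C_*]$.
\item On $\Fix f^n$, the sign of $\det(I-Df^n)$ is $(-1)^{\dim E^u}\iota^n$, for a constant $\iota=\pm1$.
\end{enumerate}
In (F4), $\iota$ records whether $f$ preserves the orientation of $E^u$. This bundle is orientable: in the Anosov case $q$ is definite, with opposite signs, on the annihilators of the stable and unstable bundles, so these are graphs over fixed subspaces.

\subsection{Twisted transfer operators}

Fix a $C^\infty$ weight $g:\T^d\to\C^{M\times M}$ and set $g_n=(g\circ f^{n-1})\cdots(g\circ f)\,g$. For real $\tau\in C^\infty(\T^d)$ and $s=\sigma+i\xi$, define
\[ \cL_su(x)=\sum_{f(y)=x}\frac{e^{-s\tau(y)}g(y)}{|\det Df(y)|}\,u(y). \]
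In the Fourier basis, the powers of $\cL_s$ have the $M\times M$ blocks
\begin{equation}\label{eq:entries}
(\cL_s^n)_{kk'}=\int e^{-sS_n\tau(x)}g_n(x)\,e^{2\pi i(k'\cdot x-k\cdot f^nx)}\,\dd x,\qquad k,k'\in\Z^d.
\end{equation}
The flat traces and the dynamical determinant are
\[ Z_n(s)=\sum_{x\in\Fix f^n}\frac{e^{-sS_n\tau(x)}\tr g_n(x)}{|\det(I-Df^n(x))|},\qquad
\mathcal D(z,s)=\exp\Big(-\sum_{n\ge1}\frac{z^n}{n}Z_n(s)\Big). \]
The determinant extends to an entire function. The \emph{resonances} of $\cL_s$ are the reciprocals of the zeros of $\mathcal D(\cdot,s)$. We write $r(s)$ for their largest modulus, or $0$ if there are none.

We need the usual Fredholm theory with polynomial control in $\xi$. A \emph{weighted space} will mean a Hilbert space of distributions with norm $\|u\|^2=\sum_kw(k)^2|\hat u(k)|^2$, where $w$ and $1/w$ are positive and grow at most polynomially. We write $\|\cdot\|_1$ for the trace norm, and $\Pi$ for the projection onto the modes $|k|\le\xi^2$.

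\begin{proposition}\label{p:Fredholm}
Fix $\tau$, a compact interval for $\sigma$, and $\theta>0$. There are a weighted space $\cH$, constants $A,C$, and a decomposition $\cL_s=N_s+K_s$ on $\cH$ such that, for $\sigma$ in that interval:
\begin{enumerate}[a.]
\item $\|N_s\|\le\theta$ and $\|K_s\|_1\le C(1+|\xi|)^A$. Moreover $\|K_s-\Pi K_s\Pi\|\to0$ as $|\xi|\to\infty$, uniformly in $\sigma$.
\item For $|z|<1/\theta$ we have $\mathcal D(z,s)=\det(I-zK_s(I-zN_s)^{-1})$. Hence $\mathcal D$ is entire in $(z,s)$, and the resonances of modulus greater than $\theta$ are the eigenvalues of $\cL_s$ on $\cH$ of modulus greater than $\theta$.
\item If $t\ge\max\{r(s),2\theta\}$, then $|Z_n(s)|\le Cn(1+|\xi|)^At^{n-1}$ for all $n\ge1$.
\end{enumerate}
\end{proposition}

The construction follows Baladi and Tsujii \cite{BT08}, with an escape function as in \cite{FRS08}. A proof is included in Appendix~\ref{a:Fredholm}.

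\subsection{Assumptions on the roof function}

The functions $\varphi_k(x)=\cos(2\pi k\cdot x)+\sin(2\pi k\cdot x)$, $k\in\Z^d$, form a real orthonormal basis of $L^2(\T^d)$.

\begin{assumption}[Random roof]\label{as:tau}
We have $\tau=\tau_0+\sum_kc_kX_k\varphi_k$, where $\tau_0\in C^\infty(\T^d,\R)$ is arbitrary and the $X_k$ are independent standard real Gaussians. The coefficients $c_k>0$ decay faster than every power of $|k|$, and $\log(1/c_k)=O(|k|^\epsilon)$ as $|k|\to\infty$ for every $\epsilon>0$.
\end{assumption}

An example is $c_k=c\exp(-\log^2(2+|k|))$, with $c>0$ as small as we like. Almost surely $\tau$ is $C^\infty$. Since $\tau_0$ is arbitrary, the almost sure statements below are prevalent in $C^\infty(\T^d,\R)$ in the sense of \cite{HSY92}. In particular they hold on a dense set. Assumptions~\ref{as:f} and~\ref{as:tau} are in force from now on.

\section{Basic idea}\label{s:Idea}

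\subsection{The variance operator $\cS_\sigma$}

An $n$-cell contributes roughly $e^{-\sigma S_n\tau}\|g_n\|/J_n$ to the integral \eqref{eq:entries}. If these contributions were independent, their squares would add. The sum of squares is generated by the following positive operator on fields of Hermitian forms:
\[ \cS_\sigma[Q](x)=\frac{e^{-2\sigma\tau(x)}}{J(x)}\,g(x)^*\,Q(f(x))\,g(x). \]
Writing $\|\cdot\|_F$ for the Frobenius norm, we set
\[ W_n(\sigma)=\int\tr\cS_\sigma^n[I]\,\dd x=\int\frac{e^{-2\sigma S_n\tau}\|g_n\|_F^2}{J_n}\,\dd x,\qquad
\varrho(\sigma)=\limsup_{n\to\infty}W_n(\sigma)^{1/(2n)}. \]
Replacing $I$ by another continuous field of inner products leaves $\varrho$ unchanged. For a scalar weight $g=e^V$ with $V$ real, (F2) gives
\begin{equation}\label{eq:pressure}
\varrho(\sigma)=\exp\tfrac12P(2V-2\sigma\tau-2\log J).
\end{equation}
If $f$ is also expanding, the adjoint $\cS_\sigma^*$ is a Ruelle operator. Its Perron root is $\varrho(\sigma)^2=\min_{Q>0}\max_x\cS_\sigma^*[Q](x)/Q(x)$, which is the optimisation over Hilbert norms of \cite{Wormell26} in the present setting.

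\subsection{Square-root cancellation}

Keeping only the sum of squares is Berry's diagonal approximation \cite{Berry85}. It neglects pairs of orbits that visit nearly the same points in a different order. Such pairs are familiar in semiclassical physics; see \cite{GO13} for a combinatorial study. The following elementary bound on their number is all we need.

\begin{lemma}\label{l:Count}
Let $Y\subset\T^d$ be finite, let $\ell\ge1$ be an integer, and put $\delta=\frac12r_0L^{-\ell}$. The set of $x$ with $\mathrm{dist}(f^jx,Y)\le\delta$ for all $0\le j<n$ is covered by $|Y|^{\lceil n/\ell\rceil}$ $n$-cells.
\end{lemma}
\begin{proof}
At each of the times $j=0,\ell,2\ell,\ldots$ below $n$, record a point of $Y$ within $\delta$ of $f^jx$. There are at most $|Y|^{\lceil n/\ell\rceil}$ records. Two points with the same record are within $2\delta$ at the recorded times, and hence within $2\delta L^\ell=r_0$ at all times below $n$.
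\end{proof}

When $Y$ is itself an orbit segment of length $n$ and $\ell=\kappa\log n$, the count is about $e^{n/\kappa}$, while $\delta$ is only polynomially small in $n$. For $n$ of order $\log\xi$, the phase $\xi\tau$ has ample randomness at that scale.

To state the consequence, call
\[ F(s)=\int\beta(x)\,e^{-sS_n\tau(x)}\,\dd\nu(x) \]
an \emph{orbit sum of length $n$} if $\beta$ is bounded, measurable and non-random, and $\nu$ is one of the two measures in (F1). Its \emph{diagonal variance} is
\[ W_F(\sigma)=\int|\beta|^2e^{-2\sigma S_n\tau}\,\dd\nu. \]
Throughout, $\Xi$ ranges over the powers of $2$.

\begin{proposition}\label{p:Cancel}
Let $B,\eta>0$. For each $\Xi$, let $\cF_\Xi$ be a non-random family of at most $\Xi^B$ orbit sums, each of length at most $B\log\Xi$. Almost surely, for all sufficiently large $\Xi$,
\[ |F(\sigma+i\xi)|^2\le\Xi^\eta\,W_F(\sigma)\qquad\text{for all }F\in\cF_\Xi,\ |\sigma|\le B,\ \Xi\le|\xi|\le2\Xi. \]
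\end{proposition}

Appendix~\ref{a:Cancel} contains the proof. What matters is that $B$ is arbitrary. At frequency $\xi$, the norms we need to compare differ by a fixed power of $\xi$, and a fixed power disappears in the $n$th root when $n=B\log\xi$ and $B\to\infty$.

\section{Location of the resonances}\label{s:Resonances}

Our first result confines the high-frequency resonances to the disc given by the variance operator. It is proved in Appendix~\ref{a:Upper}.

\begin{theorem}\label{t:Upper}
Almost surely, the following holds for all $\sigma_1\le\sigma_2$ and all $t>\max\{\varrho(\sigma_1),\varrho(\sigma_2)\}$. There are a weighted space $\cH$, given by Proposition~\ref{p:Fredholm} with some $\theta<t/2$, and constants $A,\xi_0$ such that
\[ \|\cL_s^n\|_{\cH}\le|\xi|^At^n\qquad\text{for all }n\ge0,\ \sigma_1\le\sigma\le\sigma_2,\ |\xi|\ge\xi_0. \]
In particular, $r(s)\le t$ for these $s$.
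\end{theorem}

For positive scalar weights the disc cannot be made smaller. We therefore obtain the conjectured value \eqref{eq:conj}, with $\phi=V-\log J$.

\begin{theorem}\label{t:Equality}
Let $g=e^V$ with $V\in C^\infty(\T^d,\R)$. Almost surely,
\[ \limsup_{\xi\to\infty}r(i\xi)=\exp\tfrac12P(2V-2\log J), \]
whether $\xi$ runs over the real numbers or over the integers.
\end{theorem}

The lower bound is proved in Appendix~\ref{a:Equality}. The polynomial prefactor in Theorem~\ref{t:Upper} lets us sum over frequencies, which gives a statement about correlations.

\begin{corollary}\label{c:Mixing}
Let $\hat f(x,\omega)=(f(x),\omega+\tau(x))$ on $\T^d\times\R/2\pi\Z$. Almost surely, for every $t>\exp\frac12P(-2\log J)$ there are finitely many $\lambda_j\in\C$ such that, for all $C^\infty$ functions $u,v$,
\[ \int u\;\overline{v\circ\hat f^n}\,\dd x\,\dd\omega=\sum_jp_j(n)\lambda_j^n+O(t^n), \]
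where the $p_j$ are polynomials depending on $u$ and $v$.
\end{corollary}
\begin{proof}
Take $g=1$ and expand $u=\sum_{\xi\in\Z}u_\xi(x)e^{i\xi\omega}$, and likewise $v$. The integral equals $2\pi\sum_\xi\langle\cL_{i\xi}^nu_\xi,v_\xi\rangle$. The norms of $u_\xi$ in $\cH$ and of $v_\xi$ in its dual decay faster than any power of $|\xi|$. By Theorem~\ref{t:Upper}, the terms with $|\xi|\ge\xi_0$ sum to $O(t^n)$. Each of the finitely many remaining operators has essential spectral radius at most $\theta<t$, and its spectral decomposition gives the expansion.
\end{proof}

\section{Counting periodic orbits}\label{s:Orbits}

When $\tau>0$, it is the roof of a suspension semiflow over $f$. If $f$ is Anosov, this is an Anosov flow. Its topological entropy $h>0$ is the solution of $P(-h\tau)=0$ \cite{PP90}. Write $|\gamma|$ for the period of a prime periodic orbit $\gamma$, and let $\pi(T)$ be the number of prime orbits with $|\gamma|\le T$. The zeta function
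\[ \zeta(s)=\prod_\gamma\big(1-e^{-s|\gamma|}\big)^{-1} \]
converges for $\re s>h$ and extends meromorphically to $\C$.

\begin{theorem}\label{t:Orbits}
Almost surely on the event $\{\min\tau>0\}$, the following hold for every $\epsilon>0$.
\begin{enumerate}[a.]
\item The function $\zeta$ has only finitely many zeros and poles in $\re s>h/2+\epsilon$.
\item Let $s_j$ be these points, and let $o_j$ be the order of $s_j$ as a pole, counted negatively for zeros. Then
\[ \pi(T)=\sum_jo_j\int_1^T\frac{e^{s_jt}}{t}\,\dd t+O\big(e^{(h/2+\epsilon)T}\big). \]
\end{enumerate}
\end{theorem}

Part (a) alone would not give part (b). For compact hyperbolic surfaces the analogue of (a) is classical, but the large number of zeros on the critical line leads to the exponent $3/4$. In Appendix~\ref{a:Orbits} we use Proposition~\ref{p:Cancel} a second time to obtain the Lindel\"of-type bound $\log\zeta(s)=O(|\xi|^\eta)$ for every $\eta>0$, and this yields the exponent $1/2$.

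\section{Examples}\label{s:Examples}

\subsection{Nonlinear circle maps}

Let $d=1$, $|f'|>1$ and $g=1$, and let $\chi_{\min}$ be the least Lyapunov exponent of an invariant measure. Since $P(-\log|f'|)=0$, the variational principle gives
\[ \tfrac12P(-2\log|f'|)\le-\tfrac12\chi_{\min}. \]
The right-hand side is the exponent obtained from the weakest expansion rate. Equality forces $-\log|f'|$ and $-2\log|f'|$ to share an equilibrium state, so that $\log|f'|$ is cohomologous to a constant. For every other map, Theorem~\ref{t:Equality} is a strict improvement.

\subsection{The cat map}

Let $f(x_1,x_2)=(2x_1+x_2,x_1+x_2)$ and $g=1$. Then $J=(3+\sqrt5)/2$ and $P(-2\log J)=-\log J$. For almost every $\tau$,
\[ \limsup_{\xi\to\infty}r(i\xi)=\frac{\sqrt5-1}{2}. \]
Some roof functions must be excluded: if $\tau$ is constant, then $r(i\xi)=1$ for every $\xi$.

\section{Conclusion}\label{s:Conclusion}

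For almost every smooth roof function, the Perron root of the variance operator determines the high-frequency spectral radius exactly. The same cancellation gives a square-root error term for periodic orbits.

The results are almost sure statements. They do not identify any particular roof function, and they do not address the Jakobson--Naud conjecture for a fixed surface. Assumption~\ref{as:tau} also excludes analytic Gaussian perturbations, whose resolution is too coarse for Lemma~\ref{l:Count}. The constant cone field is needed only for Proposition~\ref{p:Fredholm} and (F4), so it is natural to ask for the same results for time changes of general Anosov flows. We have not proved that extension.

\appendix

\section{Proof of Proposition~\ref{p:Cancel}}\label{a:Cancel}

We split off a tiny independent part of $\tau$ and use it to bound high moments of $F$. Fix $B$, $\eta$ and an integer $p\ge1$. All statements in this appendix are for $\Xi$ sufficiently large in terms of these. Put
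\[ n_*=\lfloor B\log\Xi\rfloor,\quad \ell=\Big\lceil\frac{3B}{\eta}\log n_*\Big\rceil,\quad \delta=\tfrac12r_0L^{-\ell},\quad \Lambda=\big\lceil\delta^{-2}(\log\Xi)^2\big\rceil,\quad b=\Xi^{-1/4}. \]
Then $\Lambda$ is at most a fixed power of $\log\Xi$. By Assumption~\ref{as:tau}, $\log(1/c_k)=o(\log\Xi)$ uniformly for $|k|_\infty\le\Lambda$, so $c_k\ge b$ for these $k$. We may therefore realise $\tau$ as a sum of independent Gaussian fields,
\[ \tau=\tau'+\psi,\qquad\psi=b\sum_{|k|_\infty\le\Lambda}X_k'\varphi_k, \]
with independent standard Gaussians $X'_k$.

For $y\in\T^d$ let $\chi_y(x)=\prod_{i=1}^d\cos^{2\Lambda}(\pi(x_i-y_i))$. This lies in the span of the $\varphi_k$ with $|k|_\infty\le\Lambda$. It satisfies $0\le\chi_y\le1$ and $\chi_y(y)=1$. Since $\cos^2(\pi t)\le e^{-t^2}$ for $|t|\le1/2$,
\begin{equation}\label{eq:bump}
\chi_y(x)\le e^{-(\log\Xi)^2}\qquad\text{if }\mathrm{dist}(x,y)\ge\delta.
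\end{equation}
For any finite real signed measure $\omega$, the Cauchy--Schwarz inequality and $\|\chi_y\|_{L^2}\le1$ give
\begin{equation}\label{eq:var}
\Var\omega(\psi)=b^2\sum_{|k|_\infty\le\Lambda}\omega(\varphi_k)^2\ge b^2\,\omega(\chi_y)^2.
\end{equation}

Let $n\le n_*$. For $\bx=(x_1,\ldots,x_p)\in(\T^d)^p$, let $\mu_\bx=\sum_{i\le p}\sum_{j<n}\delta_{f^jx_i}$ be the sum of point masses along the $p$ orbit segments. Call $\bx$ and $\by$ \emph{linked} if the supports of $\mu_\bx$ and $\mu_\by$ are within Hausdorff distance $\delta$. This relation is symmetric. If $\bx$ and $\by$ are not linked, some point $y$ of one support is further than $\delta$ from the other. By \eqref{eq:bump}, this point satisfies
\begin{equation}\label{eq:unlinked}
|(\mu_\bx-\mu_\by)(\chi_y)|\ge1-pn_*e^{-(\log\Xi)^2}\ge\tfrac12.
\end{equation}

\begin{lemma}\label{l:Schur}
Let $\nu$ be either measure in (F1). For every $H\in L^2(\nu^p)$,
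\[ \iint_{\bx,\by\text{ linked}}|H(\bx)||H(\by)|\,\dd\nu^p\dd\nu^p\le\Xi^{\eta p}\int|H|^2\,\dd\nu^p. \]
\end{lemma}
\begin{proof}
Fix $\bx$, and apply Lemma~\ref{l:Count} with $Y$ the support of $\mu_\bx$. If $\by$ is linked to $\bx$, each $y_i$ lies in a set of $\nu$-measure at most $C_*(pn_*)^{\lceil n_*/\ell\rceil}$. The logarithm of this bound is at most $(1+o(1))\eta n_*/(3B)$, which is less than $\eta\log\Xi$. So the $\by$ linked to $\bx$ have $\nu^p$-measure at most $\Xi^{\eta p}$. Now use $|H(\bx)||H(\by)|\le\frac12(|H(\bx)|^2+|H(\by)|^2)$ and symmetry.
\end{proof}

Let $W_F'$ be the diagonal variance computed with $\tau'$ in place of $\tau$.

\begin{lemma}\label{l:Moment}
If $F$ has length $n\le n_*$, $|\sigma|\le B+1$ and $|\xi|\ge\Xi/2$, then
\[ \bE\big[\,|F(s)|^{2p}\mid\tau'\,\big]\le3\,\Xi^{\eta p}\,W_F'(\sigma)^p. \]
\end{lemma}
\begin{proof}
Put $H(\bx)=\prod_i\beta(x_i)e^{-sS_n\tau'(x_i)}$, so that $\int|H|^2\dd\nu^p=W_F'(\sigma)^p$. The conditional moment equals
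\[ \iint H(\bx)\overline{H(\by)}\;\bE\big[e^{-s\mu_\bx(\psi)-\bar s\mu_\by(\psi)}\big]\,\dd\nu^p\dd\nu^p. \]
The Gaussian expectation has modulus
\[ \exp\Big(\frac{\sigma^2}{2}\Var(\mu_\bx+\mu_\by)(\psi)-\frac{\xi^2}{2}\Var(\mu_\bx-\mu_\by)(\psi)\Big). \]
The first variance is at most $2b^2(2\Lambda+1)^d(2pn_*)^2=o(1)$. So the modulus is at most $2$, and linked pairs contribute at most $2\,\Xi^{\eta p}W_F'(\sigma)^p$ by Lemma~\ref{l:Schur}.

For unlinked pairs, \eqref{eq:var} and \eqref{eq:unlinked} bound the modulus by $2\exp(-\Xi^{3/2}/32)$. The torus is covered by $O(L^{dn})$ $n$-cells, so $\nu(\T^d)$ is at most a fixed power of $\Xi$. Since $(\int|H|\,\dd\nu^p)^2\le\nu(\T^d)^pW_F'(\sigma)^p$, unlinked pairs contribute at most $W_F'(\sigma)^p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:Cancel}]
Discard those $F$ for which $\beta=0$ almost everywhere. Let $\Omega=\{s:|\sigma|\le B+1,\ \Xi/2\le|\xi|\le3\Xi\}$ and
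\[ U=\sum_{F\in\cF_\Xi}\int_\Omega\frac{|F(s)|^{2p}}{W_F'(\sigma)^p}\,\dd\sigma\,\dd\xi. \]
Lemma~\ref{l:Moment} gives $\bE U\le C\Xi^{B+1+\eta p}$. Also $\bE\|\psi\|_\infty\le Cb\Lambda^d$ and $\bE\|\tau\|_\infty^2<\infty$. By Markov's inequality,
\begin{equation}\label{eq:good}
U\le\Xi^{B+2+\eta p},\qquad\|\psi\|_\infty\le\Xi^{-1/8},\qquad\|\tau\|_\infty\le\log\Xi
\end{equation}
hold outside an event of probability $O((\log\Xi)^{-2})$.

Assume \eqref{eq:good}, and let $|\sigma|\le B$ and $\Xi\le|\xi|\le2\Xi$. For $s'=\sigma'+i\xi'$ in the disc of radius $(\log\Xi)^{-2}$ about $s$, the difference $\sigma'S_n\tau'-\sigma S_n\tau$ is uniformly bounded. Hence $W_F'(\sigma')\le CW_F(\sigma)$ on this disc. As $F$ is entire, the sub-mean-value inequality gives
\[ |F(s)|^{2p}\le C(\log\Xi)^4\,\Xi^{B+2+\eta p}\,W_F(\sigma)^p. \]
Choosing $p>(B+3)/\eta$, we get $|F(s)|^2\le\Xi^{2\eta}W_F(\sigma)$.

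The event that this last bound fails depends only on $\tau$, and its probability is summable over the powers of $2$. The Borel--Cantelli lemma, with $\eta$ replaced by $\eta/2$, completes the proof.
\end{proof}

\section{Proof of Proposition~\ref{p:Fredholm}}\label{a:Fredholm}

We first order the Fourier modes so that $\cL_s$ is triangular up to a smoothing operator.

\begin{lemma}\label{l:Escape}
There are $c>0$ and $E:\Z^d\to\Z$, with $|E(k)|\le C\log(2+|k|)$, such that if $(k,k')\ne(0,0)$ and $E(k')\le E(k)$, then
\[ |k'-Df(x)^Tk|>c(|k|+|k'|)\qquad\text{for all }x. \]
\end{lemma}
\begin{proof}
By compactness, $q(Df(x)^Tk)\ge q(k)+2c_0|k|^2$ for some $c_0>0$. Suppose that $(k,k')\ne(0,0)$ and that $|k'-Df(x)^Tk|\le c(|k|+|k'|)$ for some $x$. If $c$ is small enough, then $|k'|\le(2L+1)|k|$, so $|k|\ge1$, and $q(k')\ge q(k)+c_0|k|^2$. Both $q(k)$ and $q(k')$ are $O(|k|^2)$. The mean value theorem therefore gives $\arsinh q(k')-\arsinh q(k)\ge c_1$ for a constant $c_1>0$. Taking $E(k)=\lfloor c_1^{-1}\arsinh q(k)\rfloor$, we find $E(k')>E(k)$.
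\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:Fredholm}]
Let $\cH$ have weight $w(k)=e^{mE(k)}$, with $m>0$ to be chosen. Let $N_s$ consist of the blocks $(\cL_s)_{kk'}$ with $E(k')>E(k)$, and let $K_s$ consist of the rest.

For part (a), let $P_j$ be the projection onto the modes with $E(k)=j$. For each $i\ge1$, the operator $\sum_jP_j\cL_sP_{j+i}$ has $L^2$ norm at most $\|\cL_s\|_{L^2}$, by orthogonality. Its norm on $\cH$ is smaller by the factor $e^{-mi}$. Summing over $i$ gives $\|N_s\|\le\|\cL_s\|_{L^2}/(e^m-1)$. The $L^2$ norm is bounded uniformly for $\sigma$ in the interval and $\xi\in\R$, so we can choose $m$ to make $\|N_s\|\le\theta$.

For the blocks of $K_s$ with $(k,k')\neq(0,0)$, Lemma~\ref{l:Escape} bounds the gradient of the phase $k'\cdot x-k\cdot f(x)$ below by $c(|k|+|k'|)$. Its higher derivatives are $O(|k|)$. Integrating by parts $p$ times in \eqref{eq:entries}, with $e^{-s\tau}g$ as the amplitude, we obtain for all $k,k'$
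\[ \|(K_s)_{kk'}\|\le C_p\,(1+|\xi|)^p\,(1+|k|+|k'|)^{-p}. \]
The trace norm on $\cH$ is at most $M\sum_{k,k'}w(k)w(k')^{-1}\|(K_s)_{kk'}\|$, and $w^{\pm1}$ grow polynomially. A large fixed $p$ gives the bound on $\|K_s\|_1$. The part of the sum with $|k|+|k'|>\xi^2$ is $O(|\xi|^{A'-p})$, with $A'$ independent of $p$, which gives the last claim of (a).

For part (b), note that $N_s$ strictly lowers $E$, so $N_s^n$ has zero diagonal blocks. The operator $\cL_s^n-N_s^n$ is trace class. Hence
\[ \tr(\cL_s^n-N_s^n)=\sum_k\int e^{-sS_n\tau(x)}\tr g_n(x)\,e^{2\pi ik\cdot(x-f^nx)}\,\dd x, \]
and the sum converges absolutely. Its terms are the Fourier coefficients of the push-forward of $e^{-sS_n\tau}\tr g_n\,\dd x$ under $x\mapsto x-f^nx$. That measure therefore has a continuous density, whose value at $0$ is the sum. Since $0$ is a regular value of the map, this value is $Z_n(s)$.

Now $I-zK_s(I-zN_s)^{-1}=(I-z\cL_s)(I-zN_s)^{-1}$. For small $z$, the logarithmic derivative of its Fredholm determinant is
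\[ -\tr\big[\cL_s(I-z\cL_s)^{-1}-N_s(I-zN_s)^{-1}\big]=-\sum_{n\ge1}z^{n-1}Z_n(s). \]
This identifies the determinant with $\mathcal D(z,s)$, and its zeros with the reciprocals of eigenvalues. The operators $N_s$ and $K_s$ are holomorphic in $s$, in operator and trace norm respectively. As $\theta$ and the interval are arbitrary, $\mathcal D$ is entire.

For part (c), $\mathcal D(\cdot,s)$ has no zeros in $|z|<1/t$, and there
\[ \re\log\mathcal D(z,s)\le\|zK_s(I-zN_s)^{-1}\|_1\le2\|K_s\|_1/t. \]
By Carath\'eodory's inequality, if $\sum_{n\ge1}a_nz^n$ has real part at most $G$ on $|z|<1/t$, then $|a_n|\le2Gt^n$. Apply this with $a_n=-Z_n(s)/n$, and enlarge $C$.
\end{proof}

\section{Proof of Theorem~\ref{t:Upper}}\label{a:Upper}

By \eqref{eq:entries}, each scalar entry of $(\cL_s^n)_{kk'}$ is an orbit sum for the measure $J_n\,\dd x$, with diagonal variance at most $W_n(\sigma)$. Those with $|k|,|k'|\le4\Xi^2$ and $n\le B\log\Xi$ number $O(\Xi^{4d}\log\Xi)$. We work on the almost sure event on which Proposition~\ref{p:Cancel} holds for these families, with $\eta=1$, for every integer $B>4d$.

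Choose $t_1$ with $\max\{\varrho(\sigma_1),\varrho(\sigma_2)\}<t_1<t$. For $\sigma\in[\sigma_1,\sigma_2]$,
\[ W_n(\sigma)\le W_n(\sigma_1)+W_n(\sigma_2)\le Ct_1^{2n}. \]
Take $\cH$ from Proposition~\ref{p:Fredholm} with $\theta=t_1/2$. Let $B\ge\max\{|\sigma_1|,|\sigma_2|\}$, and let $\Xi\le|\xi|<2\Xi$. The exponents $A_1,A_2$ below do not depend on $B$, although the meaning of ``$\xi$ large'' does.

Summing the bounds for the individual entries against the polynomial weights gives, for large $\xi$,
\begin{equation}\label{eq:lowblock}
\|\Pi\cL_s^j\Pi\|\le|\xi|^{A_1}t_1^j\qquad(0\le j\le B\log\Xi).
\end{equation}
Write $\cL_s=R+K$ with $K=\Pi K_s\Pi$. By Proposition~\ref{p:Fredholm}a, $\|R\|\le t_1$ for large $\xi$, and $\|K\|$ is polynomially bounded. Expanding $\cL_s^n$ according to the first and last occurrences of $K$ gives
\[ \cL_s^n=R^n+\sum_{i+i'=n-1}R^iKR^{i'}+\sum_{i+j+i'=n-2}R^iK\,(\Pi\cL_s^j\Pi)\,KR^{i'}. \]
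There are $O(n^2)$ terms, so \eqref{eq:lowblock} yields, for large $\xi$,
\[ \|\cL_s^n\|\le|\xi|^{A_2}t_1^n\qquad(0\le n\le B\log\Xi). \]

Now fix $B$ so large that $B\log(t/t_1)>A_2+1$. With $n_*=\lfloor B\log\Xi\rfloor$, we get $\|\cL_s^{n_*}\|\le t^{n_*}$ for large $\xi$. Dividing an arbitrary $n$ by $n_*$ with remainder gives $\|\cL_s^n\|\le|\xi|^{A_2}t^n$. Finally, $r(s)\le t$ by Proposition~\ref{p:Fredholm}b. \qed

\section{Proof of Theorem~\ref{t:Equality}}\label{a:Equality}

The upper bound is Theorem~\ref{t:Upper} together with \eqref{eq:pressure}. For the lower bound, we show that some trace is as large as its diagonal variance predicts. Write
\[ Z_n(i\xi)=\sum_{x\in\Fix f^n}\beta(x)e^{-i\xi S_n\tau(x)},\qquad\beta(x)=\frac{e^{S_nV(x)}}{|\det(I-Df^n(x))|}>0, \]
and put $W=\sum_x\beta(x)^2$. By (F2) and (F3), $W^{1/(2n)}\to\varrho(0)$ as $n\to\infty$.

\begin{lemma}\label{l:LargeTrace}
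Fix $B>0$ and let $n=\lfloor B\log\Xi\rfloor$. Almost surely, for all large $\Xi$, there is an integer $\xi\in[\Xi^{1/2},\Xi]$ with $|Z_n(i\xi)|^2\ge W/4$.
\end{lemma}
\begin{proof}
We use the notation of Appendix~\ref{a:Cancel} with $\eta=1/16$. Sums over $\xi$ and $\xi'$ run over the integers in $[\Xi^{1/2},\Xi]$. Expand
\[ \sum_\xi\Big(1-\frac\xi\Xi\Big)|Z_n(i\xi)|^2=\sum_{x,y}\beta(x)\beta(y)\sum_\xi\Big(1-\frac\xi\Xi\Big)e^{-i\xi(\mu_x-\mu_y)(\tau)}=T_1+T_2, \]
where $T_1$ collects the linked pairs $(x,y)$ and $T_2$ the unlinked ones. Both are real, by symmetry.

The Fej\'er kernel is non-negative and equals $\Xi$ at the origin. So the real part of the inner sum is always at least $-2\,\Xi^{1/2}$, and it is at least $\Xi/2-2\,\Xi^{1/2}$ when $x=y$. By Lemma~\ref{l:Schur} with $p=1$,
\[ T_1\ge\tfrac12\Xi W-2\,\Xi^{1/2+\eta}W\ge\tfrac38\Xi W. \]

Next we bound $T_2$ in mean square. We have
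\[ \bE T_2^2\le\sum_{x_1,\ldots,x_4}\prod_{i=1}^4\beta(x_i)\sum_{\xi,\xi'}e^{-\frac12\Var\omega(\psi)},\qquad
\omega=\xi(\mu_{x_1}-\mu_{x_2})+\xi'(\mu_{x_3}-\mu_{x_4}), \]
where $x_1$ and $x_2$ are required to be unlinked. There are two kinds of quadruple.

Suppose first that $(x_1,x_3)$ and $(x_2,x_4)$ are unlinked. At a point $y$ witnessing this, \eqref{eq:bump} gives
\[ |\omega(\chi_y)|\ge\Xi^{1/2}-2n\,\Xi\,e^{-(\log\Xi)^2}\ge\tfrac12\Xi^{1/2}. \]
By \eqref{eq:var}, the exponential is then at most $\exp(-\Xi^{1/2}/8)$. Since $|\Fix f^n|$ is at most a fixed power of $\Xi$, these quadruples contribute $o(W^2)$.

The remaining quadruples have total weight at most $\Xi^{2\eta}W^2$, by Lemma~\ref{l:Schur} with $p=2$. Fix one of them, and choose $y$ as in \eqref{eq:unlinked} for the pair $x_1,x_2$. For fixed $\xi'$, the quantity $\omega(\chi_y)$ is an affine function of $\xi$ whose slope has modulus at least $1/2$. By \eqref{eq:var}, the sum over $\xi$ is $O(1/b)=O(\Xi^{1/4})$, and so the sum over $\xi,\xi'$ is $O(\Xi^{5/4})$.

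Altogether $\bE T_2^2\le C\,\Xi^{11/8}W^2$, so $|T_2|>\Xi W/8$ has probability $O(\Xi^{-5/8})$. By the Borel--Cantelli lemma, almost surely $T_1+T_2\ge\Xi W/4$ for all large $\Xi$. The sum over $\xi$ has at most $\Xi$ terms, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Equality}]
Work on the event that Lemma~\ref{l:LargeTrace} holds for every integer $B$. Suppose that, for some $0<t<\varrho(0)$, we have $r(i\xi)\le t$ for all large integers $\xi$. Proposition~\ref{p:Fredholm}c, with $\theta=t/2$, then gives
\[ W^{1/2}\le Cn\,\Xi^At^n,\qquad n=\lfloor B\log\Xi\rfloor, \]
for large $\Xi$, where $A$ does not depend on $B$. Taking $n$th roots and letting $\Xi\to\infty$ gives $\varrho(0)\le e^{A/B}t$. This is false for large $B$. So the upper limit along the integers is at least $\varrho(0)$, and hence so is the upper limit along the reals.
\end{proof}

\section{Proof of Theorem~\ref{t:Orbits}}\label{a:Orbits}

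For $\re s>h$,
\[ \log\zeta(s)=\sum_{n\ge1}\frac{Y_n(s)}n,\qquad Y_n(s)=\sum_{x\in\Fix f^n}e^{-sS_n\tau(x)}. \]
We use Ruelle's factorisation \cite{Ruelle76}. Let $Z_n^{(j)}$ be the flat traces for the weight $g=\iota\wedge^jDf$, where $0\le j\le d$. The identity $\det(I-G)=\sum_j(-1)^j\tr\wedge^jG$ and (F4) give
\begin{equation}\label{eq:forms}
Y_n(s)=\sum_{j=0}^d(-1)^{j+\dim E^u}Z_n^{(j)}(s).
\end{equation}
Thus $\zeta$ is an alternating product of the corresponding determinants at $z=1$, and it is meromorphic by Proposition~\ref{p:Fredholm}b. By (F3) and (F2), each of these weights has $\varrho(\sigma)\le\exp\frac12P(-2\sigma\tau)$.

We work on the event that $\tau>0$, that Theorem~\ref{t:Upper} holds for these $d+1$ weights, and that Proposition~\ref{p:Cancel} holds for the families $\{Y_n:n\le B\log\Xi\}$, for all integers $B$ and all rational $\eta>0$.

\begin{lemma}\label{l:Lindelof}
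Let $h/2<\sigma_1<h$. There is $\xi_0$ such that $\zeta$ has no zeros or poles in $\{\sigma\ge\sigma_1,\ |\xi|\ge\xi_0\}$. For every $\eta>0$, we have $\zeta'(s)/\zeta(s)=O(|\xi|^\eta)$ as $|\xi|\to\infty$, uniformly on compact subintervals of $\sigma_1<\sigma<h+2$.
\end{lemma}
\begin{proof}
Since $\tau>0$ and $2\sigma_1>h$, we have $P(-2\sigma_1\tau)<0$. Choose $t$ with $\exp\frac12P(-2\sigma_1\tau)<t<1$. For $\sigma_1\le\sigma\le h+2$ and $|\xi|\ge\xi_0$, Theorem~\ref{t:Upper}, Proposition~\ref{p:Fredholm}c and \eqref{eq:forms} give
\[ |Y_n(s)|\le Cn|\xi|^At^n\qquad(n\ge1). \]
So the series for $\log\zeta$ converges locally uniformly in this region, and $\zeta$ has no zeros or poles there. There are none in $\re s>h$ either.

By (F2), the diagonal variance of $Y_n$ is at most $Ct^{2n}$. For large $\Xi\le|\xi|<2\Xi$, Proposition~\ref{p:Cancel} therefore gives $|Y_n(s)|\le C\,\Xi^\eta t^n$ for $n\le B\log\Xi$. Using this for the short orbits and the previous bound for the long ones,
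\[ |\log\zeta(s)|\le C\,\Xi^\eta+C\,\Xi^At^{B\log\Xi}. \]
The second term is bounded once $B$ is large. Cauchy's estimate gives the bound on $\zeta'/\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Orbits}]
We may assume $\epsilon<h/2$. Part (a) follows from Lemma~\ref{l:Lindelof} and meromorphy.

For part (b), choose $\sigma\in(h/2,h/2+\epsilon/2)$ such that $\zeta$ has no zero or pole with real part $\sigma$. For now, let $s_j$ range over the finitely many zeros and poles with real part greater than $\sigma$. Put
\[ \Psi(T)=\sum_{\gamma,\ m\ge1:\ m|\gamma|\le T}|\gamma|, \]
so that $-\zeta'(s)/\zeta(s)=\int e^{-sT}\,\dd\Psi(T)$ for $\re s>h$. For $0<\Delta\le1$, Perron's formula gives the absolutely convergent integral
\[ \Psi_\Delta(T):=\frac1\Delta\int_T^{T+\Delta}\Psi(t)\,\dd t=\frac1{2\pi i}\int_{\re s=h+1}-\frac{\zeta'(s)}{\zeta(s)}\,\frac{e^{sT}}s\,\frac{e^{s\Delta}-1}{s\Delta}\,\dd s. \]
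By Lemma~\ref{l:Lindelof} with $0<\eta<1$, we may move the contour to $\re s=\sigma$. The new integral is at most
\[ Ce^{\sigma T}\int_\R(1+|\xi|)^{\eta-1}\min\Big\{1,\frac1{\Delta|\xi|}\Big\}\,\dd\xi\le Ce^{\sigma T}\Delta^{-\eta}. \]
The residue at $s_j$ is $o_je^{s_jT}/s_j+O(e^{hT}\Delta)$, because $\re s_j\le h$.

Monotonicity gives $\Psi_\Delta(T-\Delta)\le\Psi(T)\le\Psi_\Delta(T)$. Taking $\Delta=e^{-hT}$ and $\eta h<\epsilon/2$, we obtain
\[ \Psi(T)=\sum_jo_j\frac{e^{s_jT}}{s_j}+O\big(e^{(h/2+\epsilon)T}\big). \]
In particular $\Psi(T)=O(e^{hT})$. The terms with $m\ge2$ then contribute $O(T\,\Psi(T/2))=O(Te^{hT/2})$, so the same expansion holds for $\vartheta(T)=\sum_{|\gamma|\le T}|\gamma|$. Integrating by parts in $\pi(T)=\int_0^Tt^{-1}\,\dd\vartheta(t)$ gives the stated formula. The $s_j$ with real part at most $h/2+\epsilon$ are absorbed into the error.
\end{proof}

\end{document}
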